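\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=black,urlcolor=black,citecolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\spin}{\mathrm{Spin}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cA}{\mathcal{A}}
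\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}

\begin{document}
\title{Ricci-flat metrics of cohomogeneity one\\ and the complex of intermediate subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a general existence theorem for complete Ricci-flat metrics on cohomogeneity one vector bundles $G\times_H V$. The hypothesis is combinatorial: a simplicial complex of subgroups between the principal isotropy group and $G$ is finite, and it has a homology class that is non-zero locally at $H$. A class of degree $q$ produces a family of asymptotically conical (AC) metrics of dimension at least $q$. If the principal orbit has an invariant vector field, there is also a transition from AC metrics to complete metrics of non-maximal volume growth. The number of isotropy summands is arbitrary and no special holonomy is assumed. The theorem applies, for example, to every tautological bundle of real rank at least three over a real or complex flag manifold.
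\end{abstract}

\tableofcontents

\section{Introduction}

Many of the basic examples of complete Ricci-flat metrics have cohomogeneity one. Among them are the K\"ahler metrics of \cite{Cal79,Ste93} and the $G_2$ and $\spin(7)$ metrics of \cite{BS89,GPP90}. For Aloff--Wallach principal orbits, the numerical work \cite{CGLP02} predicted families of asymptotically locally conical (ALC) $\spin(7)$ metrics that end in an asymptotically conical (AC) metric. This was confirmed for $N_{1,0}$ in \cite{Leh22}. Chi constructed ALC families for all $N_{k,l}$ in \cite{Chi21b}, and asked whether they have AC limits and whether there are complete solutions without special holonomy. The AC limits were found in \cite{Chi25}. Complete metrics without special holonomy were constructed in \cite{BB82,WW98,Boh98,Boh99,Win17,Chi19,Chi21a}, among other works. These constructions integrate the equations explicitly, or use barriers and monotone quantities for a particular system. Accordingly, their principal orbits have few isotropy summands, or are products of Einstein manifolds or circle bundles over such products.

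For compact \emph{homogeneous} Einstein manifolds there is a general theory. By \cite{WZ86,BWZ04,Boh04}, existence on $G/K$ follows from the topology of a graph or a simplicial complex built from the subgroups between $K$ and $G$. The purpose of this article is to prove a theorem of the same kind for complete Ricci-flat metrics of cohomogeneity one.

Let $G$ be a compact Lie group, not necessarily connected, with closed subgroups $K\subset H\subsetneq G$. Let $H$ act orthogonally on $V=\R^{p+1}$, where $p\geq 2$, and suppose that the unit sphere is $\mathbb{S}^p=H/K$. The vector bundle
$$M=G\times_H V$$
has principal orbit $G/K$ and singular orbit $\Sigma=G/H$. A complete invariant Ricci-flat metric $dt^2+g_t$ on $M$ is called \emph{AC} if $t^{-2}g_t$ converges to an invariant Einstein metric on $G/K$ as $t\to\infty$. We assume that $G/K$ is connected with finite fundamental group. By Myers' theorem, the finiteness is necessary for an AC metric to exist.

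Define
$$\cJ=\{\text{closed subgroups } K\subsetneq J\subsetneq G \mid J/K \text{ is connected with finite fundamental group}\}.$$
\emph{We assume throughout that $\cJ$ is finite.} This is automatic if the isotropy summands of $G/K$ are pairwise inequivalent, or if $N_G(K)/K$ is finite. Let $\Delta$ be the simplicial complex whose simplices are the chains in $\cJ$. It is a variant of the complex in \cite{Boh04}, and $H$ is one of its vertices. We call $H$ \emph{$q$-essential} if the map
$$\widetilde H_q(\Delta)\longrightarrow H_q(\Delta,\Delta\setminus\{H\})$$
is non-zero for some field of coefficients. For example, $H$ is $0$-essential exactly when it is an isolated vertex and is not the only vertex. Our main theorems are the following.

\begin{theorem}\label{thm:main1}
If $H$ is $q$-essential, then $M$ admits a complete $G$-invariant AC Ricci-flat metric. Moreover, the metrics of fixed volume on $\Sigma$ that are induced by such AC metrics form a set of covering dimension at least $q$.
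\end{theorem}

\begin{theorem}\label{thm:main2}
Suppose in addition that $G/K$ has a non-zero invariant vector field. Then $M$ admits a closed, connected, non-compact family of complete invariant Ricci-flat metrics with fixed volume of $\Sigma$. The AC metrics form a non-empty compact subset of the family, and all other members have non-maximal volume growth. In particular, some AC metric is a limit of complete Ricci-flat metrics with non-maximal volume growth.
\end{theorem}

The family in Theorem \ref{thm:main2} is a subset of the finite dimensional manifold $\cP$ of initial conditions defined in Section \ref{sec:local}. The hypothesis can often be checked by inspection, and we give two applications. \emph{Generic holonomy} means that the restricted holonomy group is $SO(\dim M)$.

\begin{theorem}\label{thm:flag}
Let $\mathbb{K}=\R$ or $\mathbb{C}$. Let $\mathsf{F}$ be the flag manifold of orthogonal splittings $\mathbb{K}^k=E_1\oplus\dots\oplus E_m$, where $m\geq2$ and $\dim_{\mathbb K} E_a=k_a\geq 1$. Suppose that $E_1$ has real rank at least $3$, and let $\mathcal{O}$ be any product of powers of the line bundles $\det E_a$. Then the conclusion of Theorem \ref{thm:main1} holds on the total space of $E_1\otimes\mathcal{O}$, with $q=m-2$. If $\mathbb{K}=\mathbb{C}$, so does the conclusion of Theorem \ref{thm:main2}.

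The AC metrics have generic holonomy if $\mathbb{K}=\R$ and all $k_a\geq 2$. If $\mathbb{K}=\mathbb{C}$ and $\mathsf{F}\neq\mathbb{CP}^2$, they have generic holonomy for all but finitely many $\mathcal{O}$.
\end{theorem}

\begin{theorem}\label{thm:root}
Let $G$ be a compact connected simple Lie group of rank $m\geq 2$ other than $G_2$, $F_4$ and $E_8$. Let $K$ be a maximal torus. Let $V\cong\mathfrak{su}(2)$ be the subalgebra determined by a root of minimal length, and let $H=K\exp V$. Then the conclusion of Theorem \ref{thm:main1} holds on the $\R^3$-bundle $G\times_H V$, with $q=m-2$. The metrics have generic holonomy unless $\fg=\mathfrak{su}(3)$.
\end{theorem}

For $\mathsf{F}=\mathbb{CP}^2$, the bundles in Theorem \ref{thm:flag} are the smooth manifolds $M^{(1)}_{k,l}$ of \cite{Chi21b}. Thus, at the level of Ricci-flat metrics, the AC limits and the transitions in \cite{Leh22,Chi21b,Chi25} have a topological cause that does not depend on the $\spin(7)$ equations. Likewise, the case $\mathfrak{su}(3)$ of Theorem \ref{thm:root} is the manifold $\Lambda^2_-\mathbb{CP}^2$ of \cite{BS89,GPP90}, while the case $E_7$ has $63$ isotropy summands.

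Some hypothesis is needed in Theorem \ref{thm:main1}. For instance, the space $SU(4)/SU(2)$ of \cite{WZ86} has no invariant Einstein metric, so its product with $\R^{p+1}$ has no $SO(p+1)\times SU(4)$-invariant AC metric. Our hypothesis is sufficient but not necessary: for the spinor bundle over $\mathbb{S}^4$ the complex $\Delta$ is a point.

The proof solves a Dirichlet problem on the disc bundle of radius $T$ by a degree argument, and then lets $T\to\infty$. Degree theory has been used for Einstein and soliton equations in \cite{And08,BC23}, and for the cohomogeneity one Dirichlet problem between two principal orbits in \cite{But18}. The main work here is compactness. We show that a solution can degenerate only by becoming flat, by producing an AC metric, or by collapsing the singular orbit along a member of $\cJ$. The homology class lets us avoid the last possibility.

Section \ref{sec:system} introduces coordinates in which the singular orbit becomes a manifold of critical points. Section \ref{sec:local} studies its unstable manifold. Section \ref{sec:global} proves the four theorems. Two lemmas on limits of homogeneous metrics are deferred to the Appendix.

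\section{The Ricci-flat cohomogeneity one system}\label{sec:system}

Fix an $\mathrm{Ad}(G)$-invariant inner product $Q$ on $\fg$ and orthogonal splittings
$$\fh=\fk\oplus\fp,\qquad \fg=\fh\oplus\fm,\qquad \fn=\fp\oplus\fm,\qquad n=\dim\fn .$$
Let $\cM$ be the space of $K$-invariant inner products on $\fn$, and put $d=\dim\cM$ and $\bar{\cM}=\cM/\R_+$. Let $\cB$ be the space of $H$-invariant inner products on $\fm$, and let $\cB_1$ be the subset where the determinant with respect to $Q$ is $1$. The unit round metric on $\mathbb{S}^p$ gives an inner product $g_S$ on $\fp$. We write $c(t)$ for a unit speed ray in $V\subset M$ fixed by $K$, and $M_T=\{t\leq T\}$ for the disc bundle of radius $T$. Elements of $\fg$ are identified with their action fields.

Consider a metric $dt^2+g_t$ with $g_t\in\cM$. Let $L$ be the shape operator of the orbits, $h=\tr L$ and $v=\sqrt{\det g_t}$. Let $r$ be the Ricci endomorphism of $g_t$. By \cite{EW00}, the Ricci tensor vanishes on vectors tangent to the orbits if and only if
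\begin{equation}\label{eq:system}
\dot g_t=2g_tL,\qquad \dot L=-hL+r .
\end{equation}
If \eqref{eq:system} holds, the contracted Bianchi identity shows that $v\Ric(\partial_t,X)$ is constant along $c$ for each $X\in\fn$. When these constants vanish, it shows that $v^2\Ric(\partial_t,\partial_t)$ is constant as well. A Ricci-flat solution also satisfies
\begin{equation}\label{eq:conservation}
\dot h=-|L|^2,\qquad h^2-|L|^2=\scal(g_t).
\end{equation}

\begin{proposition}\label{prop:extend}
If a Ricci-flat solution has $h\geq0$ on $(0,T)$, then $h\leq n/t$ and the solution extends beyond $T$. It exists for all $t>0$ if and only if $h$ never becomes negative.
\end{proposition}
\begin{proof}
The inequality $\dot h\leq -h^2/n$ gives the bound. It also gives blow-up in finite time once $h<0$. If $h\geq 0$, then $\int_{t_0}^T|L|^2\leq h(t_0)$, so $g_t$ stays in a compact subset of $\cM$ as $t\to T$. Then $L$ is bounded by \eqref{eq:conservation}.
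\end{proof}

We use two further standard facts. Let $|\Rm|$ be the largest absolute value of a sectional curvature at a point. The first fact follows from the Riccati equation.
\begin{itemize}
\item[(R)] Where $|\Rm|\leq\rho^{-2}$, if the least eigenvalue of $L$ is below $-2/\rho$, then it decreases and reaches $-\infty$ in time less than $\rho$. The same holds for $-L$ in backward time.
\end{itemize}
The second is Reilly's formula \cite{Rei77}. If $u$ is a vector valued harmonic function on a compact Ricci-flat manifold, with outward normal derivative $\dot u$ on the boundary, then
\begin{equation}\label{eq:reilly}
\int_{\partial}\Big(h|\dot u|^2+2\langle \dot u,\Delta_\partial u\rangle+\langle L\nabla_\partial u,\nabla_\partial u\rangle\Big)=-\int|\nabla^2u|^2\leq 0 .
\end{equation}

We now change coordinates. Let $D_\epsilon$ act as the identity on $\fh$ and as multiplication by $\epsilon$ on $\fm$. The bracket $D_\epsilon^{-1}[D_\epsilon\,\cdot\,,D_\epsilon\,\cdot\,]$ is polynomial in $\epsilon$. At $\epsilon=0$ it is the bracket of $H\ltimes\fm$, with $\fm$ abelian. Let $r_\epsilon(x)$ be the Ricci endomorphism of $x\in\cM$ for this bracket, and let $\pi$ be the projection of $\fn$ onto $\fp$. Define
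$$\epsilon=t,\qquad x=t^{-2}D_t^*g_t,\qquad y=tD_t^{-1}LD_t .$$
With $'$ denoting $t\frac{d}{dt}$, the system \eqref{eq:system} becomes the smooth autonomous system
\begin{equation}\label{eq:new}
\epsilon'=\epsilon,\qquad x'=2xy-\pi x-x\pi,\qquad y'=y+[\pi,y]-(\tr y)y+r_\epsilon(x).
\end{equation}
Its phase space consists of the triples with $\epsilon\in\R$, $x\in\cM$ and $y$ a $K$-equivariant $x$-symmetric endomorphism. Multiplying the metric by $\lambda^2$ sends $(\epsilon,x,y)$ to $(\lambda\epsilon,D_\lambda^*x,D_\lambda^{-1}yD_\lambda)$.

Finally we collect some group theory. A subgroup lies in $\cJ\cup\{K,G\}$ exactly when it has the form $KS$, where $S$ is connected, semisimple and normalized by $K$. Hence any subgroup generated by members of $\cJ$ lies in $\cJ\cup\{G\}$.

\begin{remark}
There are finitely many conjugacy classes of such $S$, and the fixed points of $K$ on each class form finitely many orbits of the identity component of the centralizer of $K$. This shows that $\cJ$ is finite if $N_G(K)/K$ is finite. If the summands of $\fn$ are pairwise inequivalent, then $\cJ$ is finite because $\fn$ has finitely many submodules.
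\end{remark}

From now until Section \ref{sec:examples}, we assume that $H$ is $q$-essential.

\begin{proposition}\label{prop:group}
\begin{enumerate}[(1)]
\item Every $K$-fixed vector in $\fn$ normalizes $\fj$ for all $J\in\cJ$. The fixed subspaces $\fm^K$ and $\fm^H$ coincide.
\item $H$ is a minimal element of $\cJ$.
\item Up to scale, $g_S$ is the only $H$-invariant Einstein metric on $\mathbb{S}^p$. Every $H$-invariant vector field on $\mathbb{S}^p$ is Killing for $g_S$. All metrics on the segment from $Q|_{\fp}$ to $g_S$ have positive scalar curvature.
\end{enumerate}
\end{proposition}
\begin{proof}
For $X\in\fn^K$, conjugation by $\exp(\R X)$ permutes the finite set $\cJ$, so it fixes each member. If $X\in\fm^K$, it follows that $[X,\fh]\subset\fh\cap\fm=0$. Since $H=KH_0$, this proves (1).

We use the classification of transitive actions on spheres \cite[7.13]{Bes87}. Suppose that the image of $H_0$ in $O(V)$ is $\spin(9)$, or one of $Sp(m)$, $Sp(m)U(1)$, $Sp(m)Sp(1)$ with $m\geq2$. Then exactly one member of $\cJ$ lies below $H$, namely the stabilizer of a Hopf fibre $\mathbb{S}^7$ or $\mathbb{S}^3$. The link of $H$ in $\Delta$ is then a cone, so $H$ is not essential.

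The remaining images are $SO(m)$, $G_2$, $\spin(7)$, $SU(m)$ and $U(m)$. For these, an intermediate subalgebra can only add a circle direction to $\fk$, which proves (2). The invariant vector fields are Hopf fields. The metric $Q|_\fp$ is round, or it is a Berger metric with positive scalar curvature. Positivity of the scalar curvature of a Berger metric is an upper bound on the ratio of its two coefficients, so it persists along the segment. The statement on Einstein metrics is in \cite{Zil82}.
\end{proof}

\section{Local Existence}\label{sec:local}

The initial value problem at a singular orbit is studied in \cite{EW00,VZ24}. We need a description of its solutions that includes the limit of small radius, so we derive one from \eqref{eq:new}. For each $b\in\cB$ there is a critical point
$$P_b=(0,\;g_S\oplus b,\;\pi),$$
which represents the flat metric on $V\times\fm$. Let $\cW$ be the set of points whose integral curves emanate from some $P_b$. Define $\beta\colon\cW\to\cB$ by sending such a point to $b$.

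\begin{lemma}\label{lem:unstable}
The set $\cW$ is an injectively immersed manifold of dimension $d$. The map $\beta$ is a submersion, and the backward flow retracts $\cW$ onto $\cB$. On $T_{P_b}\cW$ the form $d\epsilon$ is non-zero, and $dx$ maps its kernel isomorphically onto $\{\xi\mid \tr_{g_S}(\xi|_\fp)=0\}$.
\end{lemma}
\begin{proof}
The linearization at $P_b$ is block triangular, and $\epsilon$ contributes the eigenvalue $1$. On $\{\epsilon=0\}$, the system describes $H\ltimes\fm$-invariant metrics on $(V\setminus0)\times\fm$. Split the variations of $x$ as $\R g_S\oplus\R b\oplus\mathcal T$, where $\mathcal T$ consists of the forms whose traces on $\fp$ and on $\fm$ both vanish.

For $x=e^{2u}g_S\oplus e^{2w}b$, the linearized equations are
$$u''+(2p-1)u'+2(p-1)u=-(n-p)w',\qquad w''+(p-1)w'=0 .$$
The eigenvalues are $-1$, $2-2p$, $1-p$ and $0$. The last one corresponds to rescaling $b$.

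Regard $\xi\in\mathcal T$ as an invariant tensor on $(V\setminus 0)\times\fm$ whose Cartesian components are homogeneous of degree $0$ on $V$. It is trace-free and $\xi(\partial_t,\cdot)=0$. We claim that it is divergence-free. The divergence of its $\fp\fp$ part is an invariant vector field on $\mathbb{S}^p$. This field is Killing, hence $L^2$-orthogonal to all divergences, hence zero. The divergence of the $\fp\fm$ part is an equivariant map $\mathbb{S}^p\to\fm$. It is constant because $\fm^K=\fm^H$, and it has mean zero. The claim follows.

Let $A\geq 0$ be the Laplacian of $\mathbb{S}^p$ acting on Cartesian components. If $\mathbf x$ is the position vector of $V$, then $\Delta(\xi(\mathbf x,\cdot))=(\Delta\xi)(\mathbf x,\cdot)+2\operatorname{div}\xi$. Hence $A$ preserves $\mathcal T$. A trace-free and divergence-free tensor on flat space solves the linearized Ricci-flat equation when its components are harmonic. So the linearized system on $\mathcal T$ is
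$$\xi''+(p-1)\xi'=A\xi .$$
An eigenvalue $j(j+p-1)$ of $A$, with $j\geq 0$ an integer, gives the exponents $j$ and $1-p-j$. We have $j=0$ exactly when $\xi$ has constant components, that is, when $\xi$ is an $H$-invariant form on $\fm$.

Thus the eigenvalue $0$ has algebraic multiplicity $\dim\cB$, and all other eigenvalues are non-zero integers. The points $P_b$ therefore form a normally hyperbolic manifold of critical points. The lemma follows from the unstable manifold theorem for such manifolds \cite{Fen79}.
\end{proof}

That theorem gives two more facts. First, near $P_b$, the points whose backward orbits remain near $P_b$ lie in an embedded piece of $\cW$. Second, each integral curve in $\cW$ approaches its critical point at the rate $O(t^\nu)$ for every $\nu<1$.

\begin{lemma}\label{lem:smooth}
A point $w\in\cW$ with $\epsilon=T>0$ represents a smooth Ricci-flat metric on $M_T$ that induces $\beta(w)$ on $\Sigma$. A point with $\epsilon=0$ represents a smooth $H\ltimes\fm$-invariant Ricci-flat metric on the product of the unit ball of $V$ with $\fm$.
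\end{lemma}
\begin{proof}
In both cases the metric is $dt^2+t^2D_{1/t}^*x$, where $x$ is taken along the backward orbit. The components of $t^2\Ric$ are smooth functions on the phase space that vanish at $P_b$. Hence $|\Ric|=O(t^{\nu-2})$. Since $v=O(t^p)$ and $p\geq2$, the constants given by the Bianchi identity vanish. So the metric is Ricci-flat for $t>0$.

The metric differs from the smooth connection metric with $x\equiv g_S\oplus b$ by a tensor of size $O(t^\nu)$ whose derivative is $O(t^{\nu-1})$. It is therefore of class $W^{1,a}$ for all $a<\infty$, and it has harmonic coordinates of class $W^{2,a}$. In these coordinates the Ricci-flat equation is an elliptic system in divergence form, quadratic in first derivatives. It holds weakly across $\{t=0\}$, which has codimension at least $3$. By elliptic regularity the metric is smooth in these coordinates, as in \cite{DK81}. The group acts by isometries, hence smoothly, and the rays are normal geodesics. So the original coordinates are those of the normal exponential map, and the metric is smooth in them too.
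\end{proof}

Put $\cW_1=\beta^{-1}(\cB_1)$, and let $\cP$ be the set of integral curves in $\cW_1\cap\{\epsilon>0\}$. The slices $\{\epsilon=T\}$ give $\cP$ the structure of an orientable manifold of dimension $d-2$, and $\beta$ descends to $\cP$. We identify an element of $\cP$ with its Ricci-flat metric. For a generic Aloff--Wallach space $d=4$, in agreement with the two parameters found in \cite{Chi21b}.

\begin{lemma}\label{lem:closed}
Let $w_i=(\epsilon_i,x_i,y_i)\in\cW$ with $\epsilon_i>0$. Rescale the corresponding metrics to have radius $1$. Suppose that their curvatures, and the shape operators of their boundaries, are then uniformly bounded.
\begin{enumerate}[(1)]
\item The restrictions $x_i|_\fp$ are uniformly equivalent to $g_S$. The quotient inner products induced by $x_i$ on $\fn/\fp\cong\fm$ are uniformly equivalent to $b_i=\beta(w_i)$.
\item If $\epsilon_i$ is bounded and $x_i$ stays in a compact subset of $\cM$, then a subsequence of $w_i$ converges in the manifold $\cW$.
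\end{enumerate}
\end{lemma}
\begin{proof}
Let $\bar t\in[0,1]$ be the rescaled distance. By (R) and the bound at $\bar t=1$, we have $-C\leq L\leq C/\bar t$. The lower bound holds along every normal geodesic, so the second fundamental form of $\Sigma$ is bounded.

For $X\in\fn$, let $X^*$ be the Jacobi field along $c$ given by $D_{\epsilon_i}X$. Its $1$-jet has size comparable to $|X|_{x_i}$ at $\bar t=1$, and hence on all of $[0,1]$. For $X\in\fp$ we have $X^*(0)=0$ and $|\dot X^*(0)|=|X|_{g_S}$. For $X\in\fm$ we have $|X^*(0)|=|X|_{b_i}$. By adding an element of $\fp$ to $X$, we can cancel the part of $\dot X^*(0)$ normal to $\Sigma$. The tangential part is given by the second fundamental form, so it is at most $C|X|_{b_i}$. This proves (1).

In the situation of (2), we may therefore assume that $b_i\to b\in\cB$. Along the backward orbit, $x$ is the Gram matrix of the fields $X^*/\bar t$ for $X\in\fp$ and $X^*$ for $X\in\fm$. By the Jacobi equation these fields are bounded in $C^1[0,1]$. Hence the orbit is within $C\bar t$ of $P_{b_i}$ when $\bar t$ is small. At a fixed small $\bar t$, the orbits lie in a compact subset of an embedded piece of $\cW$, so they subconverge in $\cW$. From there to $\bar t=1$ they stay in a compact subset of the phase space, by the bound on $L$.
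\end{proof}

\begin{lemma}\label{lem:rigid}
Let $w=(0,x,y)\in\cW$. If $\tr y>0$ and $x=\lambda^2g_S\oplus b$ with $b\in\cB$, then $w=P_b$.
\end{lemma}
\begin{proof}
We use Reilly's formula, in the spirit of \cite{MW16}. Rescale so that the boundary is the product of the unit sphere with flat $\fm$, and divide by a lattice in $\fm$. Write $h=h_1+h_2$, where $h_1$ and $h_2$ are the traces of $L$ over $\fp$ and $\fm$ at the boundary.

Apply \eqref{eq:reilly} to the harmonic extension of the projection to $\fm$, whose differential is defined on the quotient. Since $h>0$, this gives $h_2\leq0$. Next apply it to the harmonic extension of the projection to $\mathbb{S}^p\subset V$. Since $h|\dot u|^2-2p\langle\dot u,u\rangle\geq -p^2/h$, this gives $hh_1\leq p^2$. By \eqref{eq:conservation},
$$h^2=p(p-1)+|L|^2\geq p(p-1)+h_1^2/p\geq p(p-1)+h^2/p .$$
Hence $p^2\leq h^2\leq hh_1\leq p^2$. Equality holds throughout, so $L=\pi$. These are the Cauchy data of the flat unit ball times $\fm$. Uniqueness for \eqref{eq:system} shows that the solution is the flat one, so $\lambda=1$ and $w=P_b$.
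\end{proof}

\section{Global Existence and Asymptotics}\label{sec:global}

\subsection{The Dirichlet problem}

Let $C\Delta$ be the cone over $\Delta$, realized as the set of $s\in[0,\infty)^{\cJ}$ whose support is a chain. Put $|s|=\sum s_J$. Following \cite{Boh04}, we associate with $s$ the iterated canonical variation
$$\gamma^0_s=Q\Big(\exp\Big(\sum_J s_J\,\mathrm{pr}_{\fj^\perp}\Big)\,\cdot\,,\,\cdot\Big)\in\cM .$$
If the support is $J_1\subset\dots\subset J_m$, then $\gamma_s^0$ equals $Q$ on $\fj_1\cap\fn$ and $e^{|s|}Q$ on $\fj_m^\perp$. If $s_H>0$, then $J_1=H$ by Proposition \ref{prop:group}.

We want the fibre $H/K$ to be round when $s_H$ is large. Fix a large number $s_0$. For $s_H\leq s_0$ put $\gamma_s=\gamma_s^0$. For $s_H\geq s_0$, obtain $\gamma_s$ from $\gamma_s^0$ by replacing $Q|_\fp$ with $(1-\chi)Q|_\fp+\chi g_S$, where $\chi=\min(s_H-s_0,1)$. The map $s\mapsto[\gamma_s]$ from $C\Delta$ to $\bar\cM$ is proper. We denote its image by $Z$.

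\begin{proposition}\label{prop:boundary}
There is a constant $C$ such that the following hold for all $s\in C\Delta$. We have $\gamma_s\geq Q/C$ and $\scal(\gamma_s)\geq 1/C$. The bracket of $\fg$ has norm at most $C$ with respect to $Q|_\fk\oplus\gamma_s$. Balls of radius $\rho\leq1$ in $(G/K,\gamma_s)$ have volume at least $\rho^n/C$.
\end{proposition}
\begin{proof}
Choose a $Q$-orthonormal basis $e_i$ of $\fn$ that diagonalizes $\gamma_s^0$, with eigenvalues $1=a_1\leq\dots\leq a_n$. Put $\mu_{ijk}=Q([e_i,e_j],e_k)$. The eigenspace filtration comes from subalgebras. So if $i<j<k$ and $\mu_{ijk}\neq0$, then $a_j=a_k$. This bounds the bracket for $\gamma_s^0$, and hence for the uniformly equivalent metric $\gamma_s$. The formula \cite[7.39]{Bes87} becomes
$$\scal(\gamma_s^0)=\sum_{i,j}\frac{|[e_i,e_j]_\fk|^2}{a_i}+\sum_{i<j<k}\mu_{ijk}^2\Big(\frac{2}{a_k}-\frac{a_i}{2a_k^2}\Big).$$
Every term is non-negative. The terms with all indices in $\fj_1$ add up to the scalar curvature of $(J_1/K,Q)$, where $J_1=G$ if $s=0$. This is positive because $J_1/K$ has finite fundamental group. For $s_H\geq s_0$, O'Neill's formula shows that $\scal(\gamma_s)$ differs from the scalar curvature of the fibre $H/K$ by $O(e^{-s_0})$. So Proposition \ref{prop:group}(3) gives the lower bound there, once $s_0$ is large.

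The map $X\mapsto\exp(X)K$ is injective on a $\gamma_s$-ball in $\fn$ of uniform radius, because $\gamma_s\geq Q/C$. On a smaller ball of uniform radius its differential is close to an isometry, by the bound on the bracket. This gives the volume estimate.
\end{proof}

\begin{proposition}\label{prop:apriori}
There are constants $C,\delta,\kappa>0$ with the following property. Suppose that a metric from $\cW$ has $g_T=\gamma_s$ for some $s\in C\Delta$, and $h(T)>0$. Then $T$ and $h(T)$ lie in $[1/C,C]$. The metric extends to $M_{T+\delta}$, with $|\Rm|+|L|\leq C$ for $|t-T|\leq\delta$, and
$$\vol B(c(0),T+\delta)\geq\kappa(T+\delta)^{n+1}.$$
\end{proposition}
\begin{proof}
At $t=T$, \eqref{eq:conservation} gives $|L|\leq h$ and $h\geq 1/C$. Hence $T\leq n/h\leq C$.

By the Peter--Weyl theorem, there is an orthogonal representation $W$ of $G$ with a vector $w\in W^K\setminus W^H$. Let $u\colon M_T\to W$ be the harmonic function with boundary values $gK\mapsto gw$. It is equivariant by uniqueness. Since $\gamma_s\geq Q/C$, both $|\nabla_\partial u|$ and $|\Delta_\partial u|$ are bounded. The boundary integrand in \eqref{eq:reilly} is constant, so
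$$h|\dot u|^2\leq C|\dot u|+Ch .$$
Thus $|du|\leq C$ on the boundary. By Bochner's formula $|du|^2$ is subharmonic, so the same bound holds on $M_T$. Now $u(c(0))\in W^H$ and $u(c(T))=w$. Therefore $\operatorname{dist}(w,W^H)\leq CT$. This bounds $T$ from below, and so $|L|\leq h\leq n/T\leq C$ at $t=T$.

In a $\gamma_s$-orthonormal basis, the system \eqref{eq:system} now has bounded coefficients and bounded data at $t=T$. This gives $\delta$ and the bounds for $|t-T|\leq\delta$. The ball in the statement contains $B(c(T),\delta)$, whose volume is bounded below by Proposition \ref{prop:boundary}.
\end{proof}

We next choose a condition on the singular orbit. For $b\in\cB$ and $J\in\cJ\cup\{G\}$, define
$$\ell_J(b)=\max_{g\in J}\ \operatorname{dist}_b(H,gH).$$
By Baire's theorem and compactness, there is an $N$ with the following property. If $J$ is generated by some groups $J_i\in\cJ$, then each element of $J$ is a product of at most $N$ elements of the $J_i$. Hence
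\begin{equation}\label{eq:join}
\ell_J\leq N\max_i\ell_{J_i}.
\end{equation}
We are free to increase $N$. Put
$$U_N=\{b\in\cB_1\mid N\ell_J(b)<\ell_G(b)\text{ for some }J\in\cJ\text{ with }J\supsetneq H\},\qquad F=\cB_1\setminus U_{2N}.$$
Note that $\overline{U_{2N}}\subset U_N$. Since $\ell_H=0$ and $H$ is minimal, we can apply \eqref{eq:join} to the group generated by $J$ and $H$ and obtain
\begin{equation}\label{eq:F}
\ell_G(b)\leq 2N^2\ell_J(b)\qquad\text{for } b\in F,\quad J\in\cJ\cup\{G\},\quad J\neq H .
\end{equation}

Fix a coefficient field and a reduced $q$-cycle $z$ of $\Delta$ whose class is non-zero at $H$. The link $\Lambda$ of $H$ is the complex of the groups $J\supsetneq H$. Write $z=H*z'+z''$, where $z''$ avoids $H$. Then $z'$ is non-zero in $\widetilde H_{q-1}(\Lambda)$. For $s\in C\Lambda$, let $b_s\in\cB_1$ be the normalization of $\gamma_s|_\fm$. For a large number $S$, put
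$$\Gamma=\{b_s\mid |s|\leq S\},\qquad\partial\Gamma=\{b_s\mid |s|=S\}\cong\Lambda .$$
The cone $Cz'$ is a relative $q$-cycle of $(\Gamma,\partial\Gamma)$.

\begin{proposition}\label{prop:alpha}
Choose $N$ large, and then $S$ large. Then $b_s\in U_{2N}$ whenever $|s|\geq S$, and there is a class $\alpha\in H^q(\cB_1,U_N)$ with $\langle\alpha,Cz'\rangle\neq0$.
\end{proposition}
\begin{proof}
If $q=0$, then $\Lambda$ and $U_N$ are empty, $\Gamma$ is a point, and we take $\alpha=1$. Assume $q\geq 1$, and let $s\in C\Lambda$ have support $J_1\subset\dots\subset J_m$. The metric $\gamma_s|_\fm$ is at most $e^{|s|}Q$, and it submerses onto $(G/J_m,e^{|s|}Q)$. Hence
\begin{equation}\label{eq:flag}
\ell_{J_1}(b_s)\leq Ce^{-|s|/2}\ell_G(b_s),\qquad \ell_G(b_s)\leq C\ell_J(b_s)\quad\text{if }J\not\subset J_m .
\end{equation}
Take $N\geq C$. The first inequality proves the first assertion.

Let $\Lambda'\supset\Lambda$ be the complex with the same vertices whose simplices are the families that generate a proper subgroup of $G$. Sending a family to the subgroup it generates defines a simplicial map from the barycentric subdivision of $\Lambda'$ to $\Lambda$. This map preserves each simplex of $\Lambda$, so its restriction to $\Lambda$ is homotopic to the identity. Hence $z'$ is non-zero in $\widetilde H_{q-1}(\Lambda')$.

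By \eqref{eq:join}, a partition of unity subordinate to the open sets $\{N\ell_J<\ell_G\}$ defines a map $\Phi\colon U_N\to\Lambda'$. For $b_s\in\partial\Gamma$, every vertex that occurs in $\Phi(b_s)$ is contained in $J_m$, by \eqref{eq:flag}. So $\Phi(b_s)$ and $s/|s|$ lie in a common simplex of $\Lambda'$, and $\Phi|_{\partial\Gamma}$ is homotopic to the inclusion of $\Lambda$. It follows that $z'\neq0$ in $\widetilde H_{q-1}(U_N)$. Hence $Cz'\neq0$ in $H_q(\cB_1,U_N)$, and $\alpha$ exists by duality over a field.
\end{proof}

Let $\cP_T\subset\cP$ be the open set of solutions that exist up to $t=T$ and have $h(T)>0$. Define $\Pi_T\colon\cP_T\to\bar\cM$ by $\Pi_T(\sigma)=[g_T]$. The solutions of our Dirichlet problem form the set
$$\cC_T=\Pi_T^{-1}(Z)\cap\beta^{-1}(F).$$

\subsection{Compactness}

We use the following results.
\begin{itemize}
\item Pointed Ricci-flat metrics with bounded curvature and a lower volume bound on unit balls subconverge smoothly. This is the Cheeger--Gromov compactness theorem.
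\item A homogeneous Ricci-flat manifold is flat \cite{AK75}.
\item Every tangent cone at infinity of a complete Ricci-flat manifold with maximal volume growth is a metric cone \cite{CC96}. Its singular set has codimension at least $4$ \cite{CN15}. If it is Euclidean, then the manifold is Euclidean \cite{Col97}.
\end{itemize}

\begin{proposition}\label{prop:decay}
Let $\kappa>0$ and $0<\theta<1$. Suppose that a metric from $\cW$ is defined on $M_R$ and has $\vol B(c(0),R)\geq\kappa R^{n+1}$. Then there is a constant $C=C(\kappa,\theta)$ such that
$$t^2|\Rm|+t|L|\leq C,\qquad \vol B(c(t),\rho)\geq \rho^{n+1}/C\qquad\text{for } t\leq\theta R,\quad \rho\leq(1-\theta)R/2 .$$
\end{proposition}
\begin{proof}
Scale so that $R=1$. The volume bound follows from the Bishop--Gromov inequality along a chain of balls centred on $c$.

Put $\theta'=(1+\theta)/2$. Suppose that the maximum of $\min(t,\theta'-t)^2|\Rm|$ on $M_{\theta'}$ tends to infinity along a sequence of metrics. Rescale so that $|\Rm|=1$ at the maximum points. A subsequence converges to a complete Ricci-flat manifold that is not flat. The geodesic $c$ converges to a line, so the limit splits off a factor $\R$. The rescaled and shifted function $t$ converges to a $1$-Lipschitz function that increases at unit speed along the line. Such a function lies between the two Busemann functions, so it is the coordinate on $\R$. Limits of elements of $G$ act transitively on its level sets. These level sets are homogeneous and Ricci-flat, hence flat, a contradiction. The bound on $L$ follows from (R), after applying the curvature bound with a larger $\theta$.
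\end{proof}

We have $\Delta t=h(t)$ and $\dot h=-|\nabla^2t|^2$. So elliptic estimates also bound all derivatives of the function $t$ at the scale $t$. Hence principal orbits converge smoothly in the limits taken below.

Let $\cA\subset\cP$ be the set of complete metrics $\sigma$ with maximal volume growth and $\beta(\sigma)\in F$.

\begin{lemma}\label{lem:bubble}
Let $\sigma_i\in\cP$ with $\beta(\sigma_i)\in F$, and let $g^i$ be a constant multiple of $\sigma_i$. Suppose that $g^i$ is defined on $M_{R_i}$ with $R_i\to\infty$, and that $\vol B(c(0),R_i)\geq\kappa R_i^{n+1}$. Suppose also that the maximum of $|\Rm|$ on $M_{R_i}$ equals $1$ and is attained in $M_{\theta R_i}$, for a fixed $\theta<1$. Then a subsequence of $\sigma_i$ converges in $\cP$ to a point of $\cA$, and the scale factors converge to a positive number.
\end{lemma}
\begin{proof}
By Proposition \ref{prop:decay}, the maximum is attained at bounded $t$. So $(g^i,c(0))$ subconverges to a complete Ricci-flat manifold $M_\infty$ that has maximal volume growth and is not flat. Let $b_i$ be the metric induced by $g^i$ on $\Sigma$. We claim that its diameter $\ell_G(b_i)$ is bounded.

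Suppose that $\ell_G(b_i)\to\infty$. Choose $t_i\to\infty$ so slowly that
$$t_i=o(R_i),\qquad t_ie^{2t_i}=o(\ell_G(b_i)),$$
and that $(t_i^{-2}g^i,c(0))$ converges to a tangent cone at infinity $X$ of $M_\infty$. Write $X=\R^j\times C(Y)$, where the cone $C(Y)$ contains no line. The vertices of $X$ are the points of $\R^j\times\{o\}$. They are all singular, since $X$ is not Euclidean.

The functions $t/t_i$ converge to a function $\bar t$ on $X$, which is the distance from its zero set. By Proposition \ref{prop:decay} the convergence is smooth where $\bar t>0$, so $\bar t$ vanishes at every vertex. Limits of elements of $G$ act transitively on $\{\bar t=0\}$, so every zero of $\bar t$ is a vertex. Thus $\bar t$ is the radial function of $C(Y)$. It follows that
$$(G/K,\ t_i^{-2}g^i_{t_i})\longrightarrow\R^j\times Y$$
in the pointed smooth sense. Here $Y$ is a closed connected manifold, and $\dim Y\geq3$ by \cite{CN15}. It is Einstein with constant $\dim Y-1$, so it has finite fundamental group.

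By Lemma \ref{lem:fibre} there are subgroups $J_i\in\cJ\cup\{G\}$ whose orbits $J_i/K$ converge to $Y$. By (R) we have $L\geq-2$ on $(0,t_i]$. So the projection $(G/K,g^i_{t_i})\to(\Sigma,b_i)$ has Lipschitz constant at most $e^{2t_i}$, and
$$\ell_{J_i}(b_i)\leq Ct_ie^{2t_i}=o(\ell_G(b_i)).$$
Now \eqref{eq:F} forces $J_i=H$ for large $i$. By Lemma \ref{lem:ebin} applied to $H/K$, the space $Y$ is isometric to an $H$-invariant metric on $\mathbb{S}^p$. By Proposition \ref{prop:group}(3) it is the unit sphere. Then $X$ is Euclidean, a contradiction. This proves the claim.

The orbits $\{t=1\}$ therefore lie in balls of bounded radius, and they converge to a closed hypersurface of $M_\infty$. By Lemma \ref{lem:ebin}, the metrics $g^i_1$ subconverge in $\cM$. By Lemma \ref{lem:closed}, the corresponding points with $\epsilon=1$ subconverge in $\cW$. In particular $b_i$ converges in $\cB$, so the scale factors and the $\sigma_i$ converge. The bounds in Proposition \ref{prop:decay} pass to the limit. They show that it exists for all $t$ and has maximal volume growth.
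\end{proof}

\begin{lemma}\label{lem:compact}
Let $\sigma_i\in\cC_{T_i}$. After passing to a subsequence, one of the following holds.
\begin{enumerate}[(a)]
\item $T_i\to T\in(0,\infty)$, and $\sigma_i$ converges to a point of $\cC_T$.
\item $T_i\to0$, and the points of $\sigma_i$ with $\epsilon=T_i$ converge in $\cW_1$ to $P_b$ for some $b\in\Gamma\setminus\partial\Gamma$.
\item $T_i\to\infty$, and $\sigma_i$ converges to a point of $\cA$.
\end{enumerate}
\end{lemma}
\begin{proof}
Rescale $\sigma_i$ so that its boundary metric is $\gamma_{s_i}$. Denote the new radius by $\tilde T_i$ and the new metric on $\Sigma$ by $\tilde b_i$. Proposition \ref{prop:apriori} applies. If the curvature is unbounded, we rescale by its maximum, and Lemma \ref{lem:bubble} gives (c). If both the curvature and $s_i$ are bounded, Lemma \ref{lem:closed} gives (a).

Suppose that the curvature is bounded and $|s_i|\to\infty$. We may assume that the support of $s_i$ is constant, and that each coordinate is bounded or tends to infinity. Let $J$ be the smallest group whose coordinate tends to infinity. The vectors of bounded $\gamma_{s_i}$-length are exactly those of $\fj\cap\fn$. Lemma \ref{lem:closed}(1) then shows that $H\subset J$, that $\ell_J(\tilde b_i)$ is bounded, and that $\ell_G(\tilde b_i)\to\infty$. By \eqref{eq:F}, $J=H$. Therefore, for large $i$,
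$$\gamma_{s_i}=g_S\oplus a_ib_{s_i'},\qquad s_i'\in C\Lambda,\quad a_i\to\infty ,$$
and $\tilde b_i$ is uniformly equivalent to $a_ib_{s_i'}$. By \eqref{eq:F} and \eqref{eq:flag}, the sequence $s_i'$ is bounded.

Return to the original scale. The factor that does this is comparable to $1/a_i$, so $T_i\to0$. At $\epsilon=T_i$ we have $x_i=\tilde T_i^{-2}g_S\oplus\lambda_ib_{s_i'}$, with $\lambda_i$ bounded away from $0$ and $\infty$. We also have $\tr y_i\geq1/C$. By Lemma \ref{lem:closed} these points subconverge in $\cW_1$. By Lemma \ref{lem:rigid} the limit is $P_b$, where $b=b_s$ for some $s\in C\Lambda$. Since $b\in F$, Proposition \ref{prop:alpha} gives $|s|<S$.
\end{proof}

\subsection{Asymptotics}

\begin{lemma}\label{lem:asymp}
Every complete metric in $\cP$ with maximal volume growth is AC. The set $\cA$ is compact.
\end{lemma}
\begin{proof}
Proposition \ref{prop:decay} applies for all $R$. After rescaling by $t^{-2}$, the orbit at distance $t\geq1$ has bounded geometry and lies in a ball of bounded radius. By Lemma \ref{lem:ebin}, the metrics $t^{-2}g_t$ with $t\geq 1$ stay in a compact subset of $\cM$.

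Use the parameter $d\eta=h\,dt$, as in \cite{Chi21b}. Put
$$\bar g=v^{-2/n}g_t,\qquad B=\frac{L}{h}-\frac1n I,\qquad E=v^{2/n}h^2,$$
and let $\bar r_0$ be the trace-free Ricci endomorphism of $\bar g$. The function $E$ is essentially the Lyapunov function of \cite{Boh99}. From \eqref{eq:system} and \eqref{eq:conservation} we obtain
$$\frac{d\bar g}{d\eta}=2\bar gB,\qquad \frac{dB}{d\eta}=\Big(|B|^2-\frac{n-1}{n}\Big)B+\frac{\bar r_0}{E},\qquad\frac{dE}{d\eta}=-2E|B|^2,$$
together with $\scal(\bar g)=E\big(\frac{n-1}{n}-|B|^2\big)$. We have $\sqrt E=n\frac{d}{dt}v^{1/n}$, and $v^{1/n}$ grows linearly. So $E$ decreases to a positive limit. Hence $B$ is bounded, and $\eta=\log v\to\infty$.

We conclude by the {\L}ojasiewicz argument for damped gradient systems \cite{HJ98}. Put $\phi=|B|+|\bar r_0|$ and $\mathcal E=\frac{n-1}{n}E-\lambda\tr(B\bar r_0)$. For a small constant $\lambda>0$, the equations above give
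$$\frac{d\mathcal E}{d\eta}\leq-\frac{\phi^2}{C},\qquad \mathcal E=\scal(\bar g)+O(\phi^2).$$
Thus $\phi$ is square integrable, and it tends to $0$ because it is Lipschitz. The limit points of $\bar g$ are critical points of the analytic function $\scal$ on metrics of determinant one, all at the level $\mathcal E_\infty=\lim\mathcal E$. The gradient of $\scal$ has norm $|\bar r_0|$. So the {\L}ojasiewicz inequality gives $(\mathcal E-\mathcal E_\infty)^\nu\leq C\phi$ for some $\nu\in[\frac12,1)$ and all large $\eta$. Hence
$$\phi\leq -C\frac{d}{d\eta}(\mathcal E-\mathcal E_\infty)^{1-\nu},$$
unless $\phi$ vanishes from some point on. In either case $\phi$ is integrable, and $\bar g$ converges to an Einstein metric. Since $v^{1/n}/t$ has a positive limit, the metric is AC.

The limit of $t^{-2}g_t$ has scalar curvature $n(n-1)$. Its volume is therefore determined by a critical value of a semialgebraic function, and there are only finitely many of these. So the asymptotic volume ratios of the metrics in $\cA$ have a positive lower bound. These metrics are not flat, since $M$ is not contractible, and their curvature tends to $0$ at infinity. Lemma \ref{lem:bubble} therefore applies to any sequence in $\cA$.
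\end{proof}

\subsection{Global metrics on $G\times_H V$}

The cone over $z$ is a locally finite $(q+1)$-cycle in $\bar\cM\cong\R^{d-1}$ supported in $Z$. Let $\zeta\in H^{d-q-2}(\bar\cM,\bar\cM\setminus Z)$ be its Poincar\'e dual. Restrict $\alpha$ to the pair $(\cB_1,U_{2N})$. Then
$$\Pi_T^*\zeta\cup\beta^*\alpha\in H^{d-2}(\cP_T,\cP_T\setminus\cC_T).$$
The set $\cC_T$ is compact by Lemma \ref{lem:compact}. After orienting $\cP$, we can evaluate this class on the fundamental class and obtain an intersection number $I(T)$. It depends only on a neighbourhood of $\cC_T$. It is unchanged by homotopies for which the total solution set is compact.

\begin{lemma}\label{lem:degree}
$I(T)\neq0$ for all $T>0$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:compact}, the set of pairs $(\sigma,T)$ with $\sigma\in\cC_T$ is compact over each compact interval of $T$. So $I(T)$ is constant, and we compute it for small $T$.

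Let $\cM'\subset\cM$ be the submanifold of dimension $d-2$ given by $\det x|_\fp=\det g_S$ and $\det x|_\fm=1$. Each $x\in\cM$ can be moved to a unique $\hat x\in\cM'$ by rescaling and applying some $D_\lambda^*$. By Lemma \ref{lem:unstable}, the map $(\epsilon,\hat x)$ is a local diffeomorphism on $\cW_1$ at each $P_b$, and it is injective on the set of these points. So it identifies a neighbourhood of $\{P_b\mid b\in\Gamma\}$ with $(-\epsilon_0,\epsilon_0)\times O$. Here $O$ is a connected precompact neighbourhood of $\Gamma\cong g_S\oplus\Gamma$ in $\cM'$. We may assume that this neighbourhood is precompact in $\cW_1$ and that $\tr y>0$ on it. For small $T$, Lemma \ref{lem:compact}(b) shows that $\cC_T\subset\{T\}\times O$.

Identify $(0,\infty)\times\cM'$ with $\bar\cM$ by $(\lambda,\hat x)\mapsto[D_{1/\lambda}^*\hat x]$. Suppose that $[\gamma_s]$ lies in $(0,\lambda_0)\times O$, with $\lambda_0$ small. Then $\gamma_s$ has a large gap after its $p$ lowest eigenvalues, and the span of their eigenvectors is close to $\fp$. Since $\cJ$ is finite, this means that $s_H$ is large. Hence the part of the cone over $z$ in $(0,\lambda_0)\times O$ is, up to sign, the product of $(0,\lambda_0)$ with the part of the cone over $z'$ in $O$.

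In these coordinates $\Pi_T$ has the form $\hat x\mapsto(\lambda(\hat x),\hat x)$ with $\lambda\leq CT$. So for small $T$, the class $\Pi_T^*\zeta$ is dual, up to sign, to the cone over $z'$ in $O$. Let $\beta_T$ be the restriction of $\beta$ to $\{T\}\times\Gamma$. By Lemma \ref{lem:compact}(b), $\cC_T$ lies in $\{T\}\times(\Gamma\setminus\partial\Gamma)$. Therefore $I(T)=\pm\langle\beta_T^*\alpha,Cz'\rangle$. As $T\to0$, the map $\beta_T$ converges uniformly to the inclusion $(\Gamma,\partial\Gamma)\to(\cB_1,U_{2N})$. Hence $I(T)=\pm\langle\alpha,Cz'\rangle\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
By Lemma \ref{lem:asymp}, it suffices to show that the compact set $A=\beta(\cA)$ has covering dimension at least $q$. The empty set has dimension $-1$, so this includes existence.

Suppose that $\dim A<q$. Then the \v Cech group $\check H^q(A,A\cap\overline{U_{2N}})$ vanishes. This group is the direct limit of $H^q(O,O')$ over pairs of open neighbourhoods. So $\alpha$ vanishes on one such pair with $O'\subset U_N$. After removing the closed set $\overline{U_{2N}}\setminus O'$ from $O$, we find that $\alpha$ vanishes in $H^q(O,O\cap U_{2N})$. By Lemma \ref{lem:compact}(c), we have $\cC_T\subset\beta^{-1}(O)$ for large $T$. Then $I(T)=0$, which contradicts Lemma \ref{lem:degree}.
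\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
Let $\mathcal R\subset\cP$ be the set of complete metrics $\sigma$ with $\beta(\sigma)\in F$. It is closed by Proposition \ref{prop:extend}. By Lemma \ref{lem:asymp}, it suffices to find a non-compact connected component of $\mathcal R$ that meets $\cA$.

Suppose there is none. A compact component of a locally compact Hausdorff space has a compact open neighbourhood, and $\cA$ is compact. So there is a precompact open set $\Omega\subset\cP$ with $\cA\subset\Omega$ and $\partial\Omega\cap\mathcal R=\emptyset$. Along each solution in the compact set $\partial\Omega\cap\beta^{-1}(F)$, the function $h$ becomes negative. We can therefore fix $T$ so large that this set is disjoint from $\cP_T$, and also $\cC_T\subset\Omega$.

Let $0\neq X\in\fn^K$. For $\lambda>0$ define a diffeomorphism $\Psi_\lambda$ of $\cM$, and of $\bar\cM$, by
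$$\Psi_\lambda(\gamma)=\gamma-(1-\lambda^2)\frac{\gamma(X,\cdot)^2}{\gamma(X,X)} .$$
Its inverse is $\Psi_{1/\lambda}$. By Proposition \ref{prop:group}(1), $\mathrm{Ad}(\exp\R X)$ preserves each $\fj$. It also preserves $Q$, and it preserves $g_S$ by Proposition \ref{prop:group}(3). So the invariant vector field given by $X$ is a Killing field of constant length for every $\gamma_s$. By O'Neill's formula,
\begin{equation}\label{eq:shrink}
\scal(\Psi_\lambda\gamma_s)\geq\scal(\gamma_s)>0\qquad\text{for }0<\lambda\leq1 .
\end{equation}

By Proposition \ref{prop:extend}, a limit of solutions in $\bar\Omega\cap\cP_T$ exists up to $t=T$ and has $h(T)\geq0$. In particular, the metrics $g_T$ of these solutions lie in a compact subset of $\cM$. For small $\lambda_0$, the largest eigenvalue of $\Psi_{1/\lambda_0}(g_T)$ is then much larger than all the others. On the other hand, the two largest eigenvalues of $\gamma_s$ are comparable. Indeed, each $G/J$ has finite fundamental group, so its dimension is at least $2$. Hence $\Psi_{1/\lambda_0}\circ\Pi_T$ misses $Z$ on $\bar\Omega\cap\cP_T$.

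Now consider the set of $(\sigma,\lambda)\in\bar\Omega\times[\lambda_0,1]$ such that $\sigma\in\cP_T$, $\beta(\sigma)\in F$ and $\Psi_{1/\lambda}\Pi_T(\sigma)\in Z$. It is compact, because \eqref{eq:conservation} and \eqref{eq:shrink} exclude $h(T)=0$ at a limit point. It does not meet $\partial\Omega\times[\lambda_0,1]$, and it is empty at $\lambda=\lambda_0$. Homotopy invariance gives $I(T)=0$, which contradicts Lemma \ref{lem:degree}.
\end{proof}

\subsection{Global metrics on bundles over flag manifolds}\label{sec:examples}

We use a simple criterion. Suppose that a reduced $q$-cycle of $\Delta$ contains, with non-zero coefficient, a maximal chain of $\cJ$ that passes through $H$. A maximal chain is not a face of any other simplex, so it does not occur in any boundary. Hence $H$ is $q$-essential.

We also note that the universal cover of an AC metric on $M$ is irreducible. It is a finite cover and has maximal volume growth. In a product splitting both factors would be non-compact and one would be non-flat, so the curvature would not tend to $0$ at infinity. By Berger's classification \cite[Chapter 10]{Bes87}, if $\dim M\neq7,8$, then either the holonomy is generic or the universal cover is K\"ahler.

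\begin{proof}[Proof of Theorem \ref{thm:flag}]
Write $U_{\mathbb K}$ for $O$ or $U$. Take
$$G=U_{\mathbb K}(k)\times U_{\mathbb K}(1),\qquad H=\prod_aU_{\mathbb K}(k_a)\times U_{\mathbb K}(1),$$
where the last factor acts by scalars on the fibres of $E_1\otimes\mathcal O$. Then $K$ projects isomorphically onto the block diagonal subgroup of $U_{\mathbb K}(k)$ with blocks of sizes $1,k_1-1,k_2,\dots,k_m$. Label these blocks $0,1,\dots,m$. The module $\fn$ is the sum of the off-diagonal blocks $\fn_{ab}$, together with one trivial summand if $\mathbb K=\mathbb C$. The summands are irreducible and pairwise inequivalent.

A group $J\in\cJ$ satisfies $\fj=\fk+[\fj,\fj]$, so it is determined by the blocks $\fn_{ab}$ that it contains. These define a partition of $\{0,\dots,m\}$ that is neither the finest nor the coarsest. Hence $\dim\Delta\leq m-2$. For a non-empty proper subset $I\subset\{0,2,\dots,m\}$, let $J_I$ be generated by $K$ and the special orthogonal or special unitary group of the sum of the blocks in $I\cup\{1\}$. The latter group is semisimple by the assumption on $E_1$, so $J_I\in\cJ$. The groups $J_I$ span a sphere of dimension $m-2$ in $\Delta$ that contains $H=J_{\{0\}}$. Thus $H$ is $(m-2)$-essential. If $\mathbb K=\mathbb C$, the trivial summand gives an invariant vector field.

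In the cases where we claim generic holonomy, $\dim M>8$ and $\fg$ has no ideal isomorphic to $\mathfrak{su}(2)$. Suppose that the universal cover is K\"ahler. Its space of parallel $2$-forms has dimension $1$ or $3$, and $\fg$ acts on this space through an abelian algebra. So there is a $\fg$-invariant parallel complex structure, and it commutes with $\fh$ on $V\oplus\fm$.

If $\mathbb K=\R$ and all $k_a\geq2$, this is impossible, because $V$ is absolutely irreducible under $\fh$ and does not occur in $\fm$. If $\mathbb K=\mathbb C$, the complex structure is $\pm\sqrt{-1}$ on $V$. On $\fm$ it is one of the finitely many invariant complex structures of $\mathsf F$. Ricci-flatness then gives
$$c_1(\mathsf F)\pm\big(c_1(E_1)+k_1c_1(\mathcal O)\big)=0,$$
which leaves finitely many $\mathcal O$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:root}]
Here $\cJ$ consists of all connected subgroups strictly between the maximal torus and $G$. The Levi subgroups given by the non-empty proper sets of simple roots span a sphere of dimension $m-2$ in $\Delta$. Consider the chains of Levi subgroups of the following types, stopping when $G$ is reached:
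\begin{gather*}
A_1\subset A_2\subset\dots\subset A_m,\qquad B_1\subset B_2\subset\dots\subset B_m,\qquad A_1\subset\dots\subset A_{m-1}\subset C_m,\\
A_1\subset\dots\subset A_{m-1}\subset D_m,\qquad A_1\subset\dots\subset A_4\subset D_5\subset E_6\subset E_7 .
\end{gather*}
Each successive quotient is an irreducible Hermitian symmetric space. So the proper subgroups in such a chain form a maximal chain of $\cJ$ that lies on the sphere. Each chain starts with a root of minimal length, and all such roots are conjugate under the Weyl group. Hence $H$ is $(m-2)$-essential. Finally, $\dim M=\dim G/K+1$ is odd, and it equals $7$ only for $\mathfrak{su}(3)$.
\end{proof}

Some questions remain open. We have not determined the precise asymptotics of the metrics with non-maximal volume growth in Theorem \ref{thm:main2}. For the complex bundles in Theorem \ref{thm:flag}, we expect them to be ALC. The degree argument also does not identify which Einstein metric on $G/K$ occurs as the link of the cone. It would be interesting to extend the method to $p=1$ and to infinite $\cJ$.

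\section{Appendix}

\subsection{Compact limits of homogeneous metrics}

\begin{lemma}\label{lem:ebin}
Let $G/K$ be a compact connected homogeneous space with finite fundamental group. Suppose that invariant metrics $\gamma_i$ converge smoothly, modulo diffeomorphisms, to a closed Riemannian manifold $Y$. Then a subsequence converges in the space of invariant metrics.
\end{lemma}
\begin{proof}
Regard the $\gamma_i$ as metrics on $Y$ that converge smoothly. By \cite[Theorem 8.1]{Ebi70}, their isometry groups can be conjugated into $\mathrm{Isom}(Y)$ by diffeomorphisms that tend to the identity. This gives homomorphisms from $[\fg,\fg]$ to the compact Lie algebra of $\mathrm{Isom}(Y)$. Such homomorphisms form a bounded set, since a compact semisimple Lie algebra has finitely many orthogonal representations of each dimension. So the action field of each element of $[\fg,\fg]$ has bounded $\gamma_i$-length. As $\fg=\fk+[\fg,\fg]$, we obtain $\gamma_i\leq CQ$. The volumes converge, so $\det\gamma_i$ is bounded below.
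\end{proof}

\subsection{Split limits of homogeneous metrics}

The next proof uses the notion of quasi-parallel mean curvature, which was introduced in \cite{LL24} to foliate regions close to the product of a sphere and a Euclidean space.

\begin{lemma}\label{lem:fibre}
Suppose that $(G/K,\gamma_i,eK)$, with $\gamma_i$ invariant, converges in the pointed smooth sense to $(\R^j\times Y,(0,y_0))$. Suppose that $Y$ is closed and connected with positive Ricci curvature. Then for large $i$ there are closed subgroups $J_i\supset K$ such that the orbits $J_i/K$ converge smoothly to $Y_0=\{0\}\times Y$.
\end{lemma}
\begin{proof}
If $j=0$, take $J_i=G$. Otherwise, regard the $\gamma_i$ as metrics on large subsets of $\R^j\times Y$ that converge to the product metric. Consider the graph of a map $f\colon Y\to\R^j$ that is small in $C^{4,\nu}$, and a metric $\gamma$ close to the product. The Laplacian of the normal connection of the graph has $j$ small eigenvalues, separated from the rest of its spectrum. Let $\Theta$ be the corresponding spectral projection and $\vec H$ the mean curvature vector. Consider the equation
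\begin{equation}\label{eq:qpmc}
(1-\Theta)\vec H=0 .
\end{equation}
It is invariant under isometries.

Identify the normal bundle with $Y\times\R^j$ by projection, and let $\Theta_0$ denote averaging over $Y$. Since $\Theta$ is close to $\Theta_0$, equation \eqref{eq:qpmc} is equivalent to $(1-\Theta_0)(1-\Theta)\vec H=0$. The linearization at $f=0$ for the product metric is $\Delta_Y$. This is an isomorphism from $\{f\in C^{4,\nu}\mid f(y_0)=0\}$ onto the maps in $C^{2,\nu}$ with mean zero. By the implicit function theorem, for large $i$ there is exactly one solution $Y_i$ for $\gamma_i$ that passes through the base point and lies in a fixed $C^{4,\nu}$-neighbourhood of $Y_0$. The same argument in higher H\"older spaces shows that $Y_i\to Y_0$ smoothly.

We claim that for large $i$, every $g\in G$ with $gK\in Y_i$ preserves $Y_i$. Let $g_i$ be any sequence with $g_iK\in Y_i$. It subconverges smoothly to an isometry of $\R^j\times Y$ that maps $(0,y_0)$ into $Y_0$. This isometry preserves the kernel of the Ricci tensor, hence the product structure, hence $Y_0$. Therefore $g_i^{-1}Y_i\to Y_0$ smoothly. These submanifolds solve \eqref{eq:qpmc} and pass through the base point, so they equal $Y_i$ for large $i$. This proves the claim.

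The stabilizer $J_i$ of $Y_i$ thus contains $K$ and acts transitively on $Y_i$. Hence $Y_i=J_i/K$.
\end{proof}

\end{document}
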